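# The optimal uniform estimate for complex Monge–Ampère equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which Orlicz norms, and which rearrangement-invariant norms, of the density control the oscillation of solutions to complex Monge–Ampère equations on compact Hermitian manifolds. The same criterion applies to fully nonlinear equations with a determinantal majorization. It is strictly weaker than Kołodziej's condition, which answers a question of Guedj and Lu. On every compact Kähler manifold we also obtain the estimate with its best leading constant, by means of a sharp Moser–Trudinger inequality.

## 1. Introduction

Throughout, $X$ is a compact connected complex manifold of dimension $n\ge2$, $\omega$ is a Hermitian form, and $\nu$ is a smooth positive volume form of mass one. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $(dd^c\log|z|^2)^n=\delta_0$. We write $\omega_\varphi=\omega+dd^c\varphi$ and $V=\int_X\omega^n$. A *weight* is a nonzero convex function $w:[0,\infty)\to[0,\infty)$ with $w(0)=0$, and $L^w$ is its Orlicz space.

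Call $\varphi\in C^\infty(X)$ an **$f$-supersolution** if

$$\omega_\varphi\wedge\omega^{n-1}\ge0\ \text{ on }X,\qquad \omega_\varphi^n\le f\nu\ \text{ a.e. on }\{\omega_\varphi\ge0\}.$$

This covers the Monge–Ampère equation. It also covers the equations $Q(\lambda(\varphi))=cf_0^{1/n}$ of [GL, Theorem B], where the eigenvalues $\lambda(\varphi)$ of $\omega_\varphi$ have positive sum and $Q(\lambda)\ge\delta(\prod\lambda_j)^{1/n}$ on $\mathbb R^n_+$. For these, take $f\nu=(c/\delta)^nf_0\,\omega^n$.

### Previous results

Extending Yau's estimate [Y], Kołodziej [K] bounded $\operatorname{osc}\varphi$ in terms of $\|f\|_{L^w}$ for solutions of $\omega_\varphi^n=f\nu$ on Kähler manifolds, provided that

$$w(t)\sim t(\log t)^n\,h(\log\log t)^n,\qquad h\text{ increasing},\qquad \int^\infty\frac{dx}{h(x)}<\infty. \tag{K}$$

Guedj and Lu [GL, Theorems A and B] deduced this from Yau's estimate and extended it to the nonlinear equations above.

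For the weights $w_p(t)\sim t(\log t)^n(\log\log t)^p$, condition (K) means $p>n$. Qiao [Q], improving on [GPT, GP], proved the estimate for $p>n$ for fully nonlinear equations, in degenerating Kähler classes and on Hermitian manifolds. The same paper shows that it can fail for $p\le n-1$. Guedj and Lu observed that *radial* solutions are bounded when $p>n-1$. They asked whether (K) is optimal, and specifically whether unbounded solutions exist for some $p\in(n-1,n)$ [GL, §2.2].

Further Orlicz estimates appear in [L, ZZ, DZZ1, DZZ2]. The latest of these, [DZZ2], still assumes (K). To my knowledge the range $n-1<p\le n$ has remained open.

### New results

For $0\le f\in L^1(\nu)$ with right-continuous decreasing rearrangement $f^*$, set

$$F_f(s)=\int_0^sf^*=\sup_{\nu(E)\le s}\int_Ef\,d\nu,$$

$$N(f)=\int_0^1F_f(s)^{1/n}\,\frac{ds}s,\qquad H(f)=\int_0^1F_f(s)\,\frac{ds}s .$$

Here $H(f)=\int_0^1f^*(s)\log(1/s)\,ds$ is the usual $L\log L$ norm. Unless stated otherwise, constants $C$ depend only on $(X,\omega,\nu)$.

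**Theorem 1 (sharp estimate).**

(a) *If $\omega$ is Kähler, every continuous $\omega$-psh function $\varphi$ with $\omega_\varphi^n\le f\nu$ satisfies*
$$\operatorname{osc}\varphi\le\frac1nN(f)+C\,(1+H(f)).$$

(b) *If $\omega$ is Kähler, every $f$-supersolution satisfies $\operatorname{osc}\varphi\le\frac1nN(f)+Ce^{H(f)/V}$.*

(c) *For any Hermitian $\omega$ there is a constant $C_0$ with the following property. Let $S(f)$ be the supremum of $\operatorname{osc}\psi$ over smooth $\psi$ with $\omega_\psi>0$ and $(\omega_\psi^n/\nu)^*\le f^*+C_0$. Then $S(f)=\infty$ if $N(f)=\infty$, and otherwise*
$$S(f)\ge\frac1nN(f)-C\,(1+H(f)).$$

So on a Kähler manifold $S(f)=\frac1nN(f)+O(1)$ on bounded subsets of $L\log L$. This is an analogue, up to bounded error, of Talenti's comparison with radial solutions [Ta].

The constant $1/n$ is optimal on every compact Kähler manifold, even if the second term is replaced by any locally bounded function of $H(f)$. Indeed, take $f^*(s)\sim s^{-1}(\log\frac1s)^{-n-1}$, so that $H(f)<\infty=N(f)$, and apply (c) to $\min(f,j)$ as $j\to\infty$.

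**Theorem 2 (uniformity in the class).** *Let $\omega$ be Kähler, and let $\alpha,A>0$ satisfy $\int_Xe^{-\alpha(u-\sup u)}d\nu\le A$ for all $\omega$-psh $u$. Then every continuous $\omega$-psh $\varphi$ with $\omega_\varphi^n\le f\nu$ satisfies*
$$\operatorname{osc}\varphi\le\frac3\alpha\bigl(\log A+N(f/V)\bigr).$$

One pair $(\alpha,A)$ works for all $\omega$ below a fixed Kähler form [GZ, Theorem 8.11]. The bound is therefore uniform in degenerating and collapsing families.

**Theorem 3 (the exact condition).** *Let $\omega$ be Hermitian and let $Y$ be a rearrangement-invariant Banach function space on $(X,\nu)$. The following are equivalent.*

1. *For each $R$, the smooth $\varphi$ with $\omega_\varphi>0$ and $\|\omega_\varphi^n/\nu\|_Y\le R$ have uniformly bounded oscillation.*
2. *For each $R$, the $f$-supersolutions with $\|f\|_Y\le R$ have uniformly bounded oscillation.*
3. *$N(|f|)<\infty$ for every $f\in Y$.*

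*For $Y=L^w$, these conditions hold if and only if*
$$\int^\infty\Bigl(\frac{t\log t}{w(t)}\Bigr)^{\frac1{n-1}}\frac{dt}t<\infty. \tag{$\star$}$$

Thus the estimates of Theorems A and B of [GL] hold under $(\star)$, and they fail for every weight violating $(\star)$. For weights of the shape used in (K), condition $(\star)$ reads $\int^\infty h^{-n/(n-1)}<\infty$, in place of $\int^\infty h^{-1}<\infty$. In particular, **$w_p$ gives a uniform estimate if and only if $p>n-1$**. Corollary 10 shows that the unbounded solutions asked for in [GL] do not exist.

The constant $1/n$ comes from the following inequality. For continuous $\omega$-psh $u$, let
$$\mathcal E(u)=\frac1{n+1}\sum_{j=0}^n\int_X(-u)\,\omega_u^j\wedge\omega^{n-j}.$$

**Theorem 4.** *Let $\omega$ be Kähler. There is $k_0$ such that for each $k\ge k_0$ and all continuous $\omega$-psh $u\le0$,*
$$\log\int_Xe^{-ku}d\nu\le\frac{k^{n+1}}{(n+1)^n}\,\mathcal E(u)+C_k .$$
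*The coefficient of $\mathcal E(u)$ is optimal.*

Inequalities of this type were proposed by Aubin and proved on compact Kähler manifolds, without the optimal coefficient in general, in [BB, DGL]. The sharp inequality on the Euclidean ball was recently obtained in [CM, DWWZ].

We do not treat the big reference forms of [DZZ1, DZZ2], and we claim the upper bound with constant $1/n$ only in the Kähler case.

## 2. Preliminaries

The function $F_f$ is concave and nondecreasing. The functional $N$ is monotone and countably subadditive, and $N(tf)=t^{1/n}N(f)$. For $0<s<1$,

$$n\|f\|_1^{1/n}\le N(f),\qquad F_f(s)\log\tfrac1s\le H(f)\le N(f)^n. \tag{2.1}$$

We use the following standard facts, for which [GZ] is a general reference. In (P2) and (P3), $\omega$ is Kähler.

**(P1)** If $u\le v$ are locally bounded psh functions, then $\mathbf 1_{\{u=v\}}(dd^cu)^n\le\mathbf 1_{\{u=v\}}(dd^cv)^n$.

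**(P2)** For continuous $h$, the largest $\omega$-psh minorant $P(h)=P_\omega(h)$ is continuous, and $\omega_{P(h)}^n$ is carried by the contact set $\{P(h)=h\}$. If $h$ is smooth, then $\omega_h\ge0$ on this set and $\omega_{P(h)}^n=\mathbf 1_{\{P(h)=h\}}\omega_h^n$ [Be, To].

**(P3)** For continuous $\omega$-psh functions $u,v$,
$$\int(u-v)\,\omega_u^n\le\mathcal E(v)-\mathcal E(u)\le\int(u-v)\,\omega_v^n.$$
In particular $\mathcal E$ is nonincreasing. Also $\sup u\ge-\mathcal E(u)/V$, and for $u\le0$,
$$0\le\mathcal E(u)\le\int(-u)\,\omega_u^n\le(n+1)\mathcal E(u).$$

**(P4)** Let $\theta=(n+1)dd^c\log(1+|z|^2)$ be the Kähler–Einstein form on $\mathbb P^n$, of volume $(n+1)^n$. Every continuous $\theta$-psh $v$ satisfies the Ding–Tian inequality [DT, Bn]
$$\log\int_{\mathbb P^n}e^{-v}\theta^n\le(n+1)^{-n}\mathcal E_\theta(v)+C_n.$$

**(P5)** For Hermitian $\omega$ and any smooth positive volume form $\Theta$, there is a smooth $\psi$ with $\omega_\psi>0$ and $\omega_\psi^n=e^\psi\Theta$ [Ch].

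**(P6)** For Hermitian $\omega$ there is $C_*$ such that $\int(\sup\varphi-\varphi)\,d\nu\le C_*$ for all smooth $\varphi$ with $\omega_\varphi\wedge\omega^{n-1}\ge0$ (see [GL, §3.1]).

We also need the Berman–Boucksom formula [BBo]: for Kähler $\omega$ and continuous $h,b$,

$$\frac d{dt}\mathcal E\bigl(P(h-tb)\bigr)=\int_Xb\,\omega^n_{P(h-tb)}. \tag{2.2}$$

To see it, put $u_t=P(h-tb)$. By (P2) and (P3), $\mathcal E(u_t)-\mathcal E(u_s)$ lies between $(t-s)\int b\,\omega_{u_s}^n$ and $(t-s)\int b\,\omega_{u_t}^n$. Moreover $u_t\to u_s$ uniformly as $t\to s$.

Finally, let $\mathbb B\subset\mathbb C^n\subset\mathbb P^n$ be the unit ball. We fix a smooth $\theta$-psh function $\sigma$ with $\theta_\sigma=0$ near $\overline{\mathbb B}$. For example, take $\sigma=(n+1)(\widetilde{\max}(\ell,2)-\ell)$, where $\ell=\log(1+|z|^2)$ and $\widetilde\max$ is a regularized maximum.

## 3. Stretching the sublevel sets

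In this section $\omega$ is Kähler, and $\varphi$ is a continuous $\omega$-psh function with
$$\sup\varphi=0,\qquad M=-\min\varphi>0,\qquad \omega_\varphi^n\le f\nu.$$
For $0\le s<M$ put
$$m(s)=\int_{\{\varphi<-s\}}\omega_\varphi^n,\qquad y(s)=\int_0^sm(t)^{-1/n}dt .$$
The function $m$ is nonincreasing, and $m(s)\ge\int_{\{\varphi<-s\}}\omega^n>0$ by the comparison principle.

The next lemma takes the envelope of a reparametrization of $\varphi$, an idea from [GL1]. A related comparison of capacities of sublevel sets in domains is used in [DWWZ].

**Lemma 5.** *Let $c>0$ and $0=s_0<\dots<s_J=s<M$. Put $\ell_j=s_{j+1}-s_j$ and $\tilde y=\sum_{j<J}\ell_j\,m(s_j)^{-1/n}$. There is a continuous $\omega$-psh function $u\le0$ with*
$$u\le-c\tilde y\ \text{ on }\{\varphi\le-s\},\qquad \mathcal E(u)\le\mathcal E(\varphi)+\frac{c^{n+1}}{n+1}\,\tilde y .$$

*Proof.* Define
$$\lambda_j=\max\{1,\,c\,m(s_j)^{-1/n}\},\qquad b_j=\min\{(-\varphi-s_j)_+,\,\ell_j\},\qquad h_j=\varphi-\sum_{i<j}(\lambda_i-1)b_i,$$
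and let $u=P(h_J)\le\varphi$. On $\{\varphi\le-s\}$ we have $u\le h_J\le-\sum\lambda_j\ell_j\le-c\tilde y$.

To estimate the energy, fix $j<J$ and $\lambda\in[1,\lambda_j]$. Put $h=h_j-(\lambda-1)b_j$, $v=P(h)$ and $U=\{\varphi<-s_j\}$. On $U$ the functions $b_i$ with $i<j$ are constant. Hence $h=\lambda\xi+\text{const}$ on $U$, where
$$\xi=\lambda^{-1}\varphi+(1-\lambda^{-1})\max(\varphi,-s_{j+1}).$$
The function $\xi$ is $\omega$-psh on $X$ and equals $\varphi$ on a neighbourhood of $X\setminus U$. Since $\omega_\xi^n$ and $\omega_\varphi^n$ have the same total mass, $\int_U\omega_\xi^n=m(s_j)$.

Both $v$ and $h$ are $\lambda\omega$-psh on $U$, and $v\le h$. By (P2) and (P1), on $U$ we have
$$\omega_v^n\le\mathbf 1_{\{v=h\}}(\lambda\omega+dd^cv)^n\le(\lambda\omega+dd^ch)^n=\lambda^n\omega_\xi^n .$$
Since $0\le b_j\le\ell_j\mathbf 1_U$, formula (2.2) gives $\frac d{d\lambda}\mathcal E(v)\le\ell_j\lambda^nm(s_j)$. Integrating over $[1,\lambda_j]$,
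$$\mathcal E(P(h_{j+1}))-\mathcal E(P(h_j))\le\ell_j\,m(s_j)\,\frac{\lambda_j^{n+1}-1}{n+1}\le\frac{c^{n+1}}{n+1}\,\ell_j\,m(s_j)^{-1/n}.$$
Sum over $j$ and use $P(h_0)=\varphi$. ∎

As the mesh of the partition tends to zero, $\tilde y\to y(s)$. From now on write $\tilde F=\min(V,F_f)$, so that

$$m(s)\le\tilde F\bigl(\nu(\varphi<-s)\bigr). \tag{3.1}$$

**Lemma 6.** *Suppose that $\nu(\varphi<-s)\le e^{D-\beta y(s)}$ for $0<s<M$, where $D\ge0$ and $\beta>0$. Then*
$$M\le\beta^{-1}\bigl(N(f)+V^{1/n}D\bigr).$$

*Proof.* The function $y$ is locally Lipschitz on $[0,M)$, and $y'=m^{-1/n}$ a.e. By (3.1), $1\le y'(s)\,\tilde F(e^{D-\beta y(s)})^{1/n}$ a.e. Integrating,
$$M\le\int_0^\infty\tilde F(e^{D-\beta y})^{1/n}dy=\frac1\beta\int_0^{e^D}\tilde F(t)^{1/n}\frac{dt}t .$$
Use $\tilde F\le F_f$ for $t\le1$ and $\tilde F\le V$ for $t\ge1$. ∎

Let $\alpha,A$ be as in Theorem 2. Then $A\ge1$ and $\nu(\varphi<-s)\le Ae^{-\alpha s}$. By (P3) and (3.1),

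$$\mathcal E(\varphi)\le\int_0^Mm(s)\,ds\le\frac1\alpha\Bigl(V\log A+\int_0^1\tilde F(t)\frac{dt}t\Bigr). \tag{3.2}$$

The last integral is at most $H(f)$, and also at most $V\,N(f/V)$.

**Proof of Theorem 2.** Apply Lemma 5 with $c=V^{1/n}$. Since $\sup u\ge-\mathcal E(u)/V$, on $\{\varphi<-s\}$ we have
$$u-\sup u\le\frac{\mathcal E(\varphi)}V-\frac n{n+1}V^{1/n}\tilde y .$$
Apply Chebyshev's inequality and let $\tilde y\to y(s)$. This gives the hypothesis of Lemma 6 with
$$\beta=\frac{n\alpha V^{1/n}}{n+1},\qquad D=\log A+\frac{\alpha\,\mathcal E(\varphi)}V .$$
By (3.2), $D\le2\log A+N(f/V)$. Hence $M\le\frac{2(n+1)}{n\alpha}\bigl(\log A+N(f/V)\bigr)$, and $2(n+1)/n\le3$. ∎

## 4. The sharp constant

We first need the sharp local inequality on arbitrary open sets. On the ball it is proved in [CM, DWWZ] through the mean field equation. Here we derive it directly from (P4).

**Lemma 7.** *Let $\Omega\subset\mathbb B$ be open. Let $u\in C(\overline\Omega)$ be psh and negative in $\Omega$, and zero on $\partial\Omega$. Then for all $k>0$,*
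$$\int_\Omega e^{-ku}\,\theta^n\le C_n\exp\Bigl[\Bigl(\frac k{n+1}\Bigr)^{n+1}\int_\Omega(-u)(dd^cu)^n\Bigr].$$

*Proof.* Replacing $u$ by $ku$, we may assume $k=1$. Extend $u$ by zero to $\mathbb P^n$ and put $v_t=P_\theta(\sigma+tu)$. On $\Omega$ the function $v_t-\sigma$ is psh and at most $tu$. By (P1) and (P2), $\theta_{v_t}^n\le t^n(dd^cu)^n$ on $\Omega$. So (2.2) gives
$$\mathcal E_\theta(v_1)\le\mathcal E_\theta(\sigma)+\frac1{n+1}\int_\Omega(-u)(dd^cu)^n .$$
Apply (P4) to $v_1$ and use $v_1\le\sigma+u$. ∎

**Proof of the inequality in Theorem 4.** Fix a Riemannian distance $d$ on $X$ of diameter at most $1$. Choose $r_0\le1/3$ so that every closed ball of radius $r_0$ lies in one of finitely many coordinate unit balls. We may assume that in each of them $\nu\le C\theta^n$ and $\omega=dd^c\rho$ with $0\le\rho\le C$.

Let $v\le0$ be continuous and $\omega$-psh. Let $B$ be a ball of radius at most $r_0$, and suppose that $v\ge-t$ on $\partial B$, where $t\ge0$. Lemma 7, applied to $v+t+\rho$ on $B\cap\{v+t+\rho<0\}$, gives

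$$\int_Be^{-kv}d\nu\le C_k\exp\Bigl[kt+\Bigl(\frac k{n+1}\Bigr)^{n+1}\int_B(-v)\,\omega_v^n\Bigr]. \tag{4.1}$$

Cutting off small multiples of $\log|z|$ in charts, we obtain $a>0$ and $\omega$-psh functions $G_p$ for $p\in X$, smooth off $p$, with
$$a\log d(\cdot,p)-C\le G_p\le a\log d(\cdot,p)\le0 .$$

Now let $u\le0$ be as in the theorem. Put $I=\mathcal E(u)/(n+1)^n$ and $u_T=\max(u,-T)$. By (P3), every continuous $\omega$-psh $v$ with $u\le v\le0$ satisfies

$$\int_X(-v)\,\omega_v^n\le(n+1)^{n+1}I. \tag{4.2}$$

*Step 1: one ball.* Let $T\ge0$, $R=e^{-T/a}$ and $v=\max(u_T,G_p)$. Then $v=u_T$ on $B(p,R)$, and $v\ge-C$ outside $B(p,r_0)$. By (4.1) and (4.2), for every $k>0$,

$$\int_{B(p,R)}e^{-ku_T}d\nu\le\int_Xe^{-kv}d\nu\le C_k\,e^{k^{n+1}I}. \tag{4.3}$$

*Step 2: truncation.* The manifold is covered by at most $Ce^{2nT/a}$ balls of radius $R$. Let $k\ge2n/a$. Applying (4.3) with $3k$ in place of $k$, we get
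$$\nu(u\le-T)\le C_k\exp\bigl(-2kT+(3k)^{n+1}I\bigr)\qquad\text{for all }T\ge0.$$
From now on fix $T=3^{n+1}k^nI$ and $R=e^{-T/a}$. Then
$$\int_X\bigl(e^{-ku}-e^{-ku_T}\bigr)d\nu=k\int_T^\infty e^{kt}\,\nu(u<-t)\,dt\le C_k .$$
It remains to bound $\int_Xe^{-ku_T}d\nu$.

*Step 3: four separated points.* Put $\eta=\frac14\,3^{-n-1}$ and $r=r_0R^{4/\eta}$. Suppose that $p_1,\dots,p_4$ have mutual distances at least $R$. Then the balls $B_i=B(p_i,r_0R)$ are disjoint. The $\omega$-psh function
$$v=\max\Bigl(u_T,\ \frac\eta4\sum_{i=1}^4G_{p_i}\Bigr)$$
satisfies $v\ge-\eta T-C$ on each $\partial B_i$, and $v=u_T$ on each $B(p_i,r)\subset B_i$.

By (4.2), some $i$ satisfies $\int_{B_i}(-v)\,\omega_v^n\le\frac14(n+1)^{n+1}I$. Since $k\eta T=\frac14k^{n+1}I$, inequality (4.1) shows that the point $p=p_i$ satisfies

$$\int_{B(p,r)}e^{-ku_T}d\nu\le C_k'\,e^{k^{n+1}I/2}. \tag{4.4}$$

The constant $C'_k$ is independent of $u$ and of the points.

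*Step 4: summation.* Call $p\in X$ good if (4.4) holds, and bad otherwise. By Step 3, a maximal $R$-separated set of bad points has at most three elements. So the bad points are covered by three balls of radius $R$, and (4.3) applies to each of these.

The good points are covered by the $r$-balls centred at a maximal $r$-separated set of good points. The number of these balls is at most
$$Cr^{-2n}=C'\exp\Bigl(\frac{8n\,3^{n+1}}{\eta a}\,k^nI\Bigr)\le C'e^{k^{n+1}I/2},$$
provided that $k\ge k_0:=16n\,3^{n+1}/(\eta a)$. Summing (4.4) over them and adding the three bad balls gives $\int_Xe^{-ku_T}d\nu\le C_ke^{k^{n+1}I}$. ∎

**Proof of Theorem 1(a).** Use the notation of Section 3. Take $k=k_0$, and let $u$ be given by Lemma 5 with $c=(n+1)/k$. By Chebyshev's inequality and Theorem 4,
$$\log\nu(\varphi<-s)\le-kc\,\tilde y+\frac{(kc)^{n+1}}{(n+1)^{n+1}}\,\tilde y+C\bigl(1+\mathcal E(\varphi)\bigr)=-n\tilde y+C\bigl(1+\mathcal E(\varphi)\bigr).$$
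Let $\tilde y\to y(s)$. By (3.2), Lemma 6 applies with $\beta=n$ and $D=C(1+H(f))$. ∎

A smaller coefficient in Theorem 4, for any fixed $k$, would give $\beta>n$ in this argument. That would contradict Theorem 1(c), proved below. So the coefficient in Theorem 4 is optimal.

**Proof of Theorem 1(b).** Normalize $\sup\varphi=0$ and, following [GL], put $\psi=P(\varphi)$. By (P2), $\omega_\psi^n\le\mathbf 1_{\{\psi=\varphi\}}f\nu$.

Let $L=-\sup\psi$. The contact set lies in $\{\varphi\le-L\}$. If $L>C_*$, then (P6) and (2.1) give
$$V\le F_f(C_*/L)\le\frac{H(f)}{\log(L/C_*)}.$$
In all cases, therefore, $L\le C_*e^{H(f)/V}$. Since $\operatorname{osc}\varphi\le L+\operatorname{osc}\psi$, part (a) finishes the proof. ∎

## 5. The lower bound: proof of Theorem 1(c)

Here $\omega$ is Hermitian and $F=F_f$. Fix coordinates $z$ on a neighbourhood of a closed unit ball $\overline{\mathbb B}\subset X$. Let $\bar\nu$ be the $U(n)$-average of $\nu$ on $\mathbb B$, and put
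$$\gamma(r)=\nu(|z|<r)=\bar\nu(|z|<r).$$
There is a constant $C_1$ such that
$$C_1^{-1}r^{2n}\le\gamma(r)\le C_1r^{2n},\qquad(1-C_1|z|)\,\bar\nu\le\nu,\qquad\omega\le C_1\,dd^c|z|^2 .$$
Fix a cut-off function $\zeta\in C_c^\infty(\mathbb B)$ equal to $1$ near $\{|z|\le1/2\}$. Let $\varepsilon>0$ be a small constant, chosen below independently of $f$. Let $r_1\in(0,1/2]$ be maximal with $F(\gamma(r_1))\le\varepsilon^n$, and put $s_1=\gamma(r_1)$.

*A radial model.* Let $q\ge0$ be a smooth radial function with compact support in $\{0<|z|<r_1\}$, such that

$$q(z)\le(1-C_1|z|)_+\,f^*(\gamma(|z|)). \tag{5.1}$$

Put $\mu(r)=\int_{|z|<r}q\,d\bar\nu$, so that $\mu\le\varepsilon^n$, and define
$$U(z)=-2\int_{|z|}^1\bigl(\varepsilon^nr^{2n}+\mu(r)\bigr)^{1/n}\frac{dr}r .$$
This is a convex increasing function of $\log|z|^2$, equal to $\varepsilon|z|^2+\text{const}$ near $0$. So it is smooth and psh. Its Monge–Ampère mass on $\{|z|<r\}$ is $\varepsilon^nr^{2n}+\mu(r)$. By radial symmetry,
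$$(dd^cU)^n=(\varepsilon\,dd^c|z|^2)^n+q\bar\nu.$$
On $\{1/2\le|z|\le1\}$ the function $\mu$ is constant, so $\|U\|_{C^2}\le C\varepsilon$ there.

*A global solution.* Put $\varphi_0=\zeta U$ and $\varphi_1=\zeta\,(U-C_1|z|^2)$. Fix $\varepsilon$ so small that $\omega_{\varphi_0}\ge\omega/2$ on $X$. On $\{|z|\le1/2\}$ we have $\omega_{\varphi_1}\le dd^cU\le\omega_{\varphi_0}$, and elsewhere $\omega_{\varphi_1}$ is uniformly bounded. Hence there are $C_0,c_0>0$, independent of $f$ and $q$, such that $\Theta=C_0\nu+q\bar\nu$ satisfies
$$\omega_{\varphi_0}^n\ge c_0\Theta\ \text{ on }X,\qquad\omega_{\varphi_1}^n\le\Theta\ \text{ on }\{\omega_{\varphi_1}\ge0\}.$$

By (P5) there is a smooth $\psi$ with $\omega_\psi>0$ and $\omega_\psi^n=e^{\psi-\varphi_1}\Theta$. At a maximum point of $\psi-\varphi_1$ we have $0<\omega_\psi\le\omega_{\varphi_1}$. It follows that $\psi\le\varphi_1$ on $X$. At a minimum point of $\psi-\varphi_0$ we have $\omega_\psi\ge\omega_{\varphi_0}$, so $e^{\psi-\varphi_1}\ge c_0$ there. Since $|\varphi_1-\varphi_0|\le C$, it follows that $\psi\ge\varphi_0-C$ on $X$.

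Comparing the origin with a point where $\zeta=0$, we obtain
$$\operatorname{osc}\psi\ge-U(0)-C.$$
Moreover $\omega_\psi^n\le\Theta\le\bigl(C_0+\mathbf 1_{\{|z|<r_1\}}f^*(\gamma(|z|))\bigr)\nu$. Therefore $(\omega_\psi^n/\nu)^*\le C_0+f^*$.

*Conclusion.* The right side of (5.1) is lower semicontinuous, so we can let $q$ increase to it on $\{0<|z|<r_1\}$. For $r\le r_1$, the limit of $\mu(r)^{1/n}$ is at least
$$(1-C_1r)_+^{1/n}F(\gamma(r))^{1/n}\ge F(r^{2n}/C_1)^{1/n}-C_1\varepsilon r .$$
Use monotone convergence and substitute $s=r^{2n}/C_1$. Since $r_1^{2n}/C_1\ge s_1/C_1^2$ and $F\le\varepsilon^n$ on $(0,s_1]$, we get
$$S(f)\ge\frac1n\int_0^{s_1}F(s)^{1/n}\frac{ds}s-C .$$
The right side is infinite when $N(f)=\infty$.

For $s>s_1$ there are two cases. Either $F(s)>\varepsilon^n$, and then $F(s)^{1/n}\le\varepsilon^{1-n}F(s)$; or $s>\gamma(1/2)$ and $F(s)^{1/n}\le\varepsilon$. So $\int_{s_1}^1F^{1/n}\,ds/s\le C(1+H(f))$, which completes the proof. ∎

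## 6. Hermitian manifolds and the exact condition

We localize at a minimum point, as is usual in the Hermitian setting (compare [GP, Q]), and then transplant the problem to $\mathbb P^n$.

**Proposition 8.** *Let $\omega$ be Hermitian. There are $\varepsilon_0,C>0$ with the following property. If $0<\tau<1$ and $\int_0^\tau F_f^{1/n}\,ds/s\le\varepsilon_0$, then every $f$-supersolution satisfies $\operatorname{osc}\varphi\le C\tau^{-2}$.*

*Proof.* Normalize $\sup\varphi=0$ and let $M=-\min\varphi=-\varphi(x_0)$. Take coordinates centred at $x_0$ and defined near $\overline{\mathbb B}$, in which $\varepsilon\,dd^c|z|^2\le\omega$ and $\nu\le C\theta^n$. The constants $\varepsilon\in(0,1]$ and $C$ can be taken independent of $x_0$. Put
$$u=\varphi+M+\varepsilon(|z|^2-1),\qquad\Omega=\mathbb B\cap\{u<0\}\subset\{\varphi<1-M\}.$$
Then $u(0)=-\varepsilon$, $u\ge0$ on $\partial\mathbb B$, and $dd^cu\le\omega_\varphi$. We claim that $N_\Omega:=N(\mathbf 1_\Omega f)$ has a uniform positive lower bound.

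Choose a smooth concave function $\kappa$ with $0\le\kappa'\le1$, $\kappa=0$ on $[-\varepsilon/4,\infty)$, and $\kappa(-\varepsilon)\le-\varepsilon/2$. The function $\kappa(u)$ has compact support in $\Omega$, and we extend it by zero to $\mathbb P^n$. For $t>0$ put $h=\sigma+t\kappa(u)$ and $v=P_\theta(h)$.

At a contact point in $\Omega$ we have $0\le\theta_h\le t\kappa'(u)\,\omega_\varphi$. So either $\theta_h=0$ or $\omega_\varphi\ge0$ at such a point. By (P2),

$$\theta_v^n\le t^n\mathbf 1_\Omega f\nu+\mathbf 1_{\{v=h\}\setminus\Omega}\,\theta_\sigma^n. \tag{6.1}$$

Suppose that $tN_\Omega\le1$. By (2.1), the first term on the right of (6.1) has mass less than $(n+1)^n$. So there is a contact point outside $\Omega$, and $\sup v\ge\min\sigma$. On the other hand $v(0)\le\sigma(0)-t\varepsilon/2$. Thus
$$\operatorname{osc}v\ge t\varepsilon/2-C.$$

Any set of normalized $\theta^n$-volume at most $s$ has $\mathbf 1_\Omega f\nu$-mass at most $F_{\mathbf 1_\Omega f}(Cs)\le CF_{\mathbf 1_\Omega f}(s)$. So (6.1) and Theorem 2 on $\mathbb P^n$ give
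$$\operatorname{osc}v\le C(1+tN_\Omega)\le2C.$$
For a large uniform $t$, these two bounds are incompatible. Fix such a $t$ and put $\varepsilon_0=1/(2t)$. Then $N_\Omega>2\varepsilon_0$, which proves the claim.

If $\nu(\Omega)\le\tau^2$, we would have
$$N_\Omega\le\int_0^{\tau^2}F_f^{1/n}\frac{ds}s+2F_f(\tau^2)^{1/n}\log\frac1\tau\le2\int_0^\tau F_f^{1/n}\frac{ds}s\le2\varepsilon_0 .$$
Hence $\nu(\Omega)>\tau^2$, and (P6) gives $M\le1+C_*\tau^{-2}$. ∎

**Proof of the equivalences in Theorem 3.** Clearly (2) implies (1).

Suppose that (3) fails for some $0\le f\in Y$. Theorem 1(c) gives potentials with arbitrarily large oscillation, whose densities have $Y$-norm at most $\|f+C_0\|_Y$. So (1) fails.

Now assume (3). By Proposition 8, statement (2) follows if $\int_0^\tau F_f^{1/n}\,ds/s\to0$ as $\tau\to0$, uniformly over $f\ge0$ with $\|f\|_Y\le R$. Suppose that this fails. Then we can choose $\eta>0$ and, inductively, functions $f_j\ge0$ with $\|f_j\|_Y\le R$ and disjoint compact intervals $I_j\subset(0,1)$ such that
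$$\int_{I_j}F_{f_j}^{1/n}\,\frac{ds}s\ge\eta.$$
Since $n\ge2$, the function $f=\sum_jj^{-n}f_j$ belongs to $Y$. But $F_f^{1/n}\ge j^{-1}F_{f_j}^{1/n}$ for each $j$, so $N(f)\ge\sum_j\eta/j=\infty$. This contradicts (3). ∎

The last assertion of Theorem 3 is the following lemma.

**Lemma 9.** *$N(f)<\infty$ for all $0\le f\in L^w$ if and only if $(\star)$ holds.*

*Proof.* The function $\phi(x)=e^{-x}w(e^x)$ is nondecreasing, and it is positive for large $x$. Below, $k$ runs over all sufficiently large integers. Condition $(\star)$ says that $\int^\infty(x/\phi(x))^{1/(n-1)}dx<\infty$. By monotonicity of $\phi$, this is equivalent to
$$(a_k)\in\ell^{n/(n-1)},\qquad\text{where } a_k=2^k\phi(2^k)^{-1/n}.$$

*Sufficiency.* After scaling, we may assume $\int w(f)\,d\nu<\infty$. Let $f_k=f\,\mathbf 1_{\{2^k\le\log f<2^{k+1}\}}$ and $m_k=\int f_k\,d\nu$. Then
$$\sum_km_k\,\phi(2^k)\le\int w(f)\,d\nu<\infty .$$
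We have $F_{f_k}(s)\le\min(m_k,\,se^{2^{k+1}})$. Splitting the integral defining $N(f_k)$ at $s=e^{-2^{k+2}}$ gives
$$N(f_k)\le2^{k+2}m_k^{1/n}+ne^{-2^{k+1}/n}=4a_k\bigl(m_k\phi(2^k)\bigr)^{1/n}+ne^{-2^{k+1}/n}.$$
This is summable by Hölder's inequality. Since $f-\sum f_k$ is bounded, subadditivity gives $N(f)<\infty$.

*Necessity.* If $(a_k)\notin\ell^{n/(n-1)}$, there is a nonnegative sequence $(b_k)\in\ell^n$ with $\sum a_kb_k=\infty$. Put $m_k=b_k^n/\phi(2^k)$, and scale $(b_k)$ so that $\sum m_k\le1$. Choose disjoint sets $E_k$ with $\nu(E_k)=m_ke^{-2^k}$, and let $f=\sum e^{2^k}\mathbf 1_{E_k}$.

Then $\int w(f)\,d\nu=\sum b_k^n<\infty$. Also $F_f\ge m_k$ on $[e^{-2^k},e^{-2^{k-1}}]$. Hence
$$N(f)\ge\sum_k2^{k-1}m_k^{1/n}=\tfrac12\sum_ka_kb_k=\infty. \qquad∎$$

We finish by answering the question of [GL] for weak solutions.

**Corollary 10.** *Let $\omega$ be Kähler, and let $f\ge0$ satisfy $\int f\,d\nu=V$ and $N(f)<\infty$. The last condition holds if $f\in L(\log L)^n(\log\log L)^p$ with $p>n-1$. Then every $\omega$-psh function with non-pluripolar Monge–Ampère measure $f\nu$ is bounded.*

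*Proof.* By dominated convergence, $N(f-\min(f,L))\to0$ as $L\to\infty$. Likewise $N(g_j)\to0$ if the functions $g_j\ge0$ are uniformly bounded and tend to $0$ in $L^1$. So there are smooth $f_j>0$ with $\int f_j\,d\nu=V$ and $N(|f_j-f|)\le2^{-j}$. By (2.1), $\sum\|f_j-f\|_1<\infty$.

Let $\varphi_j$ be Yau's solution of $\omega_{\varphi_j}^n=f_j\nu$ with $\sup\varphi_j=0$. These functions are uniformly bounded by Theorem 2. After passing to a subsequence, they converge in $L^1$ to a bounded $\omega$-psh function $\varphi$.

The functions $(\sup_{l\ge j}\varphi_l)^*$, where the star now denotes upper semicontinuous regularization, decrease to $\varphi$. By Bedford–Taylor theory their Monge–Ampère measures dominate $(\inf_{l\ge j}f_l)\,\nu$. Since $\inf_{l\ge j}f_l\to f$ in $L^1$, we get $\omega_\varphi^n\ge f\nu$. Equality holds because the masses agree. Solutions of full Monge–Ampère mass are unique up to an additive constant [Di], so all of them are bounded. ∎
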